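\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[The spectral gap of a $q$-ample line bundle]{The spectral gap of the Hodge-Dolbeault operator of a $q$-ample line bundle and a converse to the Andreotti-Grauert theorem}
\author{Claude}
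\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $q$-ample line bundle $L$ on a projective manifold of dimension $n$, we prove that the square of the Hodge-Dolbeault operator of $L^p$ is bounded below by $e^{-Cp}$ in degrees greater than $q$. No assumption is made on the curvature. We deduce that $L$ carries a metric with corners whose curvature has at least $\lfloor n/(q+1)\rfloor$ positive eigenvalues everywhere. This number is optimal for $n\le 2q+2$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The Bergman kernel of high powers of a line bundle $L$ is well understood when the curvature is non-degenerate, of any signature. Its expansion is due to Ma and Marinescu \cite{MM06} and to Berman and Sj\"ostrand \cite{BS}, and Lu \cite{Lu} found the second coefficient. Behind these results is the vanishing theorem of Andreotti and Grauert \cite{AG} in its quantitative form (see \cite{MM07}). If the curvature has at least $n-q$ positive eigenvalues at each point of an $n$-fold, then, for a suitable metric on the manifold, the Kodaira Laplacian of $L^p$ is bounded below by a multiple of $p$ in degrees $>q$. Thus curvature gives a spectral gap, and the gap gives the vanishing of cohomology.

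Demailly, Peternell and Schneider \cite{DPS} asked whether, on a projective manifold, the vanishing gives back the curvature condition. For $q=0$ this is classical. It holds on surfaces and for semi-ample bundles by Matsumura \cite{Mats} (see also Demailly \cite{Dem}), and for $q=n-1$ by Yang \cite{Yang}. Ottem \cite{Ott} found topological counterexamples for $n/2-1<q<n-2$. Obstructions of another kind appeared with the counterexamples to Griffiths' conjecture of Du and Xie \cite{DX} and of \cite{OAI}, and with the Finsler version of Liu and Wan \cite{LW}.

These examples leave open what the vanishing does imply. For a general $L$ with $0<q<n-1$, we know of no earlier lower bound for the spectrum, and of no curvature statement beyond the one positive eigenvalue given by \cite{Yang}. In this paper we reverse both implications for every line bundle, with a loss which cannot be avoided in general.

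Let $X$ be a connected complex projective manifold of dimension $n$ with a Hermitian metric, and let $0\le q<n$. Let $(L,h^L)$ be a holomorphic Hermitian line bundle and $(E,h^E)$ a holomorphic Hermitian vector bundle on $X$. Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$ and $\theta=c_1(L,h^L)$, so that $h^Le^{-u}$ has curvature form $\theta+dd^cu$. We write
\[
D_p=\sqrt2\,(\db+\db^{\,*})
\]
for the Hodge-Dolbeault operator on $\Omega^{0,\bullet}(X,L^p\otimes E)$.

\begin{defn}
The bundle $L$ is \emph{$q$-ample} if, for every coherent sheaf $\mathcal F$, we have $H^j(X,L^p\otimes\mathcal F)=0$ for $j>q$ and $p\gg1$.

It is \emph{$r$-positive with corners} if there is a continuous function $u$ on $X$ which is locally the maximum of finitely many smooth functions $f_i$, such that each $\theta+dd^cf_i$ has at least $n-r$ positive eigenvalues at every point.
\end{defn}

Our first main result is a spectral gap with no hypothesis on $\theta$.

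\begin{thm}\label{tA}
Let $L$ be $q$-ample. For every $E$ and every choice of the metrics there is $C>0$ such that, for $p$ large enough,
\begin{equation}\label{gap}
\|D_p\alpha\|^2\ge e^{-Cp}\|\alpha\|^2\qquad\text{for }\alpha\in\Omega^{0,j}(X,L^p\otimes E),\ j>q.
\end{equation}
\end{thm}

The exponential rate cannot be improved. Indeed, take the metrics on $X$ and $E$ flat near a point, and let $h^L=e^{|z|^2}$ there. A cut-off of $e^{-p|z|^2}d\bar z_1\wedge\dots\wedge d\bar z_n$ then has Rayleigh quotient $O(e^{-cp})$.

The second main result is a converse to the Andreotti-Grauert theorem.

\begin{thm}\label{tB}
A $q$-ample line bundle on $X$ is $r$-positive with corners for
\[
r=n-\Big\lfloor\frac n{q+1}\Big\rfloor .
\]
\end{thm}

For instance, a $1$-ample line bundle has a metric with corners with at least $\lfloor n/2\rfloor$ positive eigenvalues. The bound is dual to the one which Diederich and Forn\ae ss \cite{DF} obtained for the smoothing of corners.

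We record two special cases. The first is the cohomological counterpart of the hypothesis of non-degenerate curvature in \cite{MM06,BS,Lu}.

\begin{cor}\label{cA}
If $L$ is $q$-ample and $L^{-1}$ is $(n-q)$-ample, then for large $p$ the kernel of $D_p$ lies in degree $q$, and $\operatorname{Spec}(D_p^2)\subset\{0\}\cup[e^{-Cp},\infty)$.
\end{cor}

\begin{cor}\label{cB}
The complement of an effective $q$-ample divisor has a continuous exhaustion function which is locally the maximum of finitely many smooth functions whose Levi forms have at least $\lfloor n/(q+1)\rfloor$ positive eigenvalues.
\end{cor}

To test these statements we adapt the degeneration idea of \cite{DX} (compare \cite{OAI,LW}) to higher rank.

\begin{prop}\label{pC}
For $1\le q\le n-2$ there is a pair $(X,L)$ as in Corollary \ref{cA} such that $L$ is not $r$-positive with corners for any $r<\min(2q,n-1)$.
\end{prop}

So Theorem \ref{tB} is optimal for $n\le2q+2$, and Theorem \ref{tA} cannot be obtained by passing to a $q$-positive metric. We do not know the optimal $r$ when $q\ge1$ and $n>2q+2$, nor how much of Theorem \ref{tB} holds for smooth metrics.

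The proof of Theorem \ref{tA} is arithmetic. Siegel's lemma produces a non-zero differential operator which is null-homotopic on a \v Cech complex, through a homotopy of small height. Commutators reduce this operator to a constant, as in Joseph's proof of Bernstein's inequality (see \cite[Ch.~9]{Cou}). This takes the place of the Frobenius morphism in Totaro's work \cite{Tot}, and it keeps track of absolute values. Theorem \ref{tB} follows by combining \eqref{gap} with Perron's method.

We shall use the following theorem of Totaro \cite[Th.~6.3 and 8.3]{Tot}: $q$-ampleness is a numerical property and defines an open cone in $N^1(X)_{\mathbb R}$. The letter $C$ denotes constants independent of $p$, and all sequences are considered for $p$ large.

\section{Cohomology with exponential growth}\label{s1}

In this section we express \eqref{gap} as the vanishing of a cohomology group, and we compute this group by finite-dimensional complexes.

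\subsection{The groups $\HH^j$}
Consider a sequence of bundles $F=(F_p)$ with $F_p=M^p\otimes E$, where $M$ is a line bundle. Let $\mathcal E^j(F)$ be the space of sequences of $(0,j)$-forms $\alpha_p$ with values in $F_p$ such that
\[
\|\alpha_p\|+\|\db\alpha_p\|\le e^{Cp}\quad\text{for some }C.
\]
Here the norms are $L^2$ norms. Two sequences which agree for large $p$ are identified. The complex $(\mathcal E^\bullet(F),\db)$ does not depend on the metrics. Denote its cohomology by $\HH^\bullet(F)$. It has the following properties.

(a) $\HH^j(F)=0$ if and only if there is $C$ such that, for large $p$, every closed $L^2$ form $\alpha$ of degree $j$ has a primitive of norm at most $e^{Cp}\|\alpha\|$. Indeed, if this fails, choose $p_k\to\infty$ and closed unit forms with no primitive of norm $\le e^{kp_k}$, and complete the sequence by zeros.

(b) Let a finite exact complex of direct sums of such sequences be given. Suppose that its maps, and a smooth contracting homotopy, are $O(e^{Cp})$ in $C^1$-norm. Then it stays exact after applying $\mathcal E^j$, so the usual long exact sequences and spectral sequences hold for $\HH^\bullet$. This applies to a fixed exact sequence of vector bundles tensored with $M^p$. It also applies to the Koszul complex of the $p$-th powers of sections $\sigma_i$ with no common zero, contracted by means of $\bar\sigma_i^{\,p}/\sum_l|\sigma_l|^{2p}$.

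(c) If $M$ is ample, then $\HH^j(F)=0$ for $j>0$, by H\"ormander's estimate.

\subsection{A finite-dimensional model}
Choose very ample bundles $A$ and $B$ with $L=B\otimes A^{-m}$ and $m\ge1$. Their complete linear systems embed $X$ in $\PP^a\times\PP^b$, with coordinates $x_i$ and $y_i$. The bigraded coordinate ring $S$ is a domain, and $S_{k,l}=H^0(X,A^k\otimes B^l)$ when $k$ and $l$ are large. We call $A^k\otimes B^l$ \emph{admissible} if $l>0$.

The \emph{length} of a polynomial is the sum of the moduli of its coefficients. Fix a monic Gr\"obner basis of the ideal of $X$. There are positive integral weights for which the leading monomial of each basis element is strictly heavier than its other monomials \cite[Prop.~1.11]{Stu}. The standard monomials form a basis of $S$. Each reduction step lowers the weight, so a monomial of degree $O(p)$ is reduced in $O(p)$ rounds. Hence:
\begin{equation}\label{red}
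\parbox{0.84\textwidth}{the coordinates of a monomial of degree $O(p)$ in the standard basis are integer polynomials in the coefficients of the Gr\"obner basis, of degree $O(p)$ and length $e^{O(p)}$.}
\end{equation}

Let $F_p=M^p\otimes E$, where $M$ is admissible and $E$ is of the form $A^k\otimes B^l$. For $I\subset\{0,\dots,a\}$ put $x_I=\prod_{i\in I}x_i$. For a large integer $N$ set
\[
C_N^j(F_p)=\bigoplus_{|I|=j+1}x_I^{-Np}\,H^0\big(X,F_p\otimes A^{|I|Np}\big),
\]
with the \v Cech differential $\delta$. These spaces have dimension $O(p^n)$, and the standard monomials provide bases.

\begin{lemma}\label{model}
For large $p$ the complex $C_N^\bullet(F_p)$ computes $H^\bullet(X,F_p)$. The sequences of cochains whose coordinates are $O(e^{Cp})$ for some $C$ form a complex which computes $\HH^\bullet(F)$. This is compatible with increasing $N$ and with multiplication by the $p$-th power of a bihomogeneous element of $S$.
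\end{lemma}

\begin{proof}
The Koszul complex of $x_0^{Np},\dots,x_a^{Np}$ resolves $F_p$ on the right by sums of the bundles $(M\otimes A^{kN})^p\otimes E$ with $k\ge1$, and $M\otimes A^{kN}$ is ample. By (b) and (c), the lemma holds with $L^2$ norms in place of coordinates.

The $L^2$ norm of $u\in S$ of degree $O(p)$ is at most $e^{Cp}$ times its largest coordinate. Conversely, let $\widehat X$ be the affine variety with ring $S$. By the mean value inequality, $|u|\le e^{Cp}\|u\|$ on any fixed compact subset of $\widehat X$. By Cartan's Theorem B and the open mapping theorem, $u$ extends to an entire function bounded by $Ce^{Cp}\|u\|$ on the unit polydisc. Take the component of this function of the bidegree of $u$, and apply Cauchy's inequalities and \eqref{red}.
\end{proof}

\section{The spectral gap}\label{s2}

In this section we prove Theorem \ref{tA}. We write $\partial^{[\gamma]}=\partial^\gamma/\gamma!$.

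Consider a sequence of elements of a finitely generated ring, or of vectors or matrices over it. We say that it has \emph{linear size} if the entries of the $p$-th term are values, at a fixed finite set of generators, of integer polynomials of degree $\le Cp$ and length $\le e^{Cp}$. This does not depend on the generators. It is preserved by products of two factors and by sums of $e^{Cp}$ terms. Complex numbers of linear size are $O(e^{Cp})$.

\subsection{Polynomials at a generic point}
The next lemma is needed when $X$ is not defined over a number field. Its proof is a discriminant argument in the manner of Gelfond; see \cite{LR} for related estimates.

\begin{lemma}\label{dio}
Let $t_1,\dots,t_d\in\C$ be algebraically independent over $\Q$, and let $c_p\in\Z[T_1,\dots,T_d]$ be non-zero polynomials of linear size. Then there are $C$ and multi-indices $\gamma=\gamma_p$ such that
\[
|\gamma|\le p,\qquad|\partial^{[\gamma]}c_p(t)|\ge e^{-Cp}.
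\]
\end{lemma}

\begin{proof}
For a non-zero integer polynomial $c$, put $\sigma(c)=\deg c+\log\mathrm M(c)$, where $\mathrm M$ is the Mahler measure. Then $\sigma$ is non-negative and additive on products, and $c$ has length $e^{O(\sigma(c))}$ \cite[\S1.6]{BG}. For $\ell\ge0$, let $m_\ell(c)$ be the mean of $\log|c|$ on the torus $|T_i-t_i|=e^{-\ell}$. It is non-increasing in $\ell$ and is at least $\log|c(t)|$. We claim that for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{lelong}
m_\ell(c)\ge-\sigma(c)(\varepsilon\ell+C_\varepsilon)\qquad\text{for all $c$ and $\ell$.}
\end{equation}

We use induction on $d$, the case $d=0$ being clear. By additivity we may take $c$ irreducible, and by induction we may assume that it has degree $k\ge1$ in $T_d$. Fix $0<\kappa<1$. Only finitely many $c$ have $\sigma(c)<1/\kappa$, and none of them vanishes at $t$. So we may assume $\sigma:=\sigma(c)\ge1/\kappa$. By monotonicity it suffices to treat $\ell\ge\ell_0(\kappa)$. Below, $C_1,C_2,C_3$ depend only on $t$.

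Write $T=(T',T_d)$ and
\[
c=c_0(T')\prod_{i=1}^k\big(T_d-t_d-\beta_i(T')\big).
\]
The discriminant $\Delta=c_0^{2k-2}\prod_{i<l}(\beta_i-\beta_l)^2$ is a non-zero element of $\Z[T']$ with $\sigma(\Delta)\le C_1\sigma^2$. Let $\nu(T')$ be the number of $i$ with $|\beta_i|\le e^{-\kappa\ell}$. On the unit polydisc about $t'$ we have $|c_0|\prod_i\max(1,|\beta_i|)\le e^{O(\sigma)}$, and therefore
\[
\log|\Delta|\le C_2\sigma^2-\kappa\ell\,\nu(\nu-1).
\]
Average over the torus in $T'$, and apply \eqref{lelong} to $\Delta$ with $\varepsilon=\kappa^3$. For $\ell\ge\ell_0(\kappa)$, the mean of $\nu(\nu-1)$ is at most $2C_1\kappa^2\sigma^2$. Hence the mean $\bar\nu$ of $\nu$ is at most $1+\sqrt{2C_1}\,\kappa\sigma\le C_3\kappa\sigma$. Jensen's formula in $T_d$ gives
\[
m_\ell(c)\ge m_\ell(c_0)-\bar\nu\ell-k\kappa\ell .
\]
Since $\sigma(c_0)\le\sigma$, the induction hypothesis for $c_0$ yields
\[
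m_\ell(c)\ge-\sigma\big((C_3+2)\kappa\ell+C'_\kappa\big).
\]
As $\kappa$ is arbitrary, \eqref{lelong} follows.

Now choose $C_4$ such that $\sigma(c_p)\le C_4p$ and such that the Taylor expansion of $c_p$ at $t$ has length at most $e^{C_4p}$. Take $\varepsilon=1/(2C_4)$. At some point of the torus we have $|c_p|\ge e^{-(\ell/2+C_4C_\varepsilon)p}$. The Taylor terms of order $>p$ contribute at most $e^{(C_4-\ell)p}$ there, which is less than half of this bound if $\ell$ is a large fixed number. So one of the $O(p^d)$ coefficients of order $\le p$ has modulus at least $e^{-Cp}$.
\end{proof}

\subsection{Differential operators on the \v Cech complex}
Given a point of $X$, renumber the coordinates so that $x_0y_0\ne0$ there and the functions $z_i=x_i/x_0$, $1\le i\le n$, are local coordinates. Choose a bihomogeneous $g\in S$, divisible by $x_0y_0$ and non-zero at the point, such that $z$ is \'etale on $\{g\neq0\}$. Then $S[1/g]$ is \'etale over $\C[z,x_0,y_0]$.

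Finitely many such elements $g_1,\dots,g_\rho$ have no common zero on $X$. After multiplying them by powers of the corresponding $x_0$ and $y_0$, we may assume that they have the same bidegree, so that they are sections of one bundle $G$. Fix one of them and call it $g$.

Let $K\subset\C$ be a finitely generated field containing the coefficients of $g/(x_0y_0)$ and of the Gr\"obner basis. Write $K=\Q(t,\vartheta)$, where $t=(t_1,\dots,t_d)$ is a transcendence basis and $\vartheta$ is integral over $\Z[t]$. Put
\[
\cR=\Z[t,\vartheta,1/f],\qquad 0\ne f\in\Z[t].
\]
Let $S_\cR$ and $S_K$ be the subrings of $S$ generated by $x,y$ over $\cR$ and over $K$. For suitable $f$, the ring $\cR$ contains the above coefficients, and $\Lambda=S_\cR[1/g]$ is \'etale over $\Z[t,z,x_0,y_0]$.

The derivations $\partial/\partial t_i$ and $\partial/\partial z_i$ of this polynomial ring extend uniquely to the fraction field of $S_K$. They commute and preserve the bidegree. We call
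\[
z^\mu\partial^{[\gamma]},\qquad|\mu|\le p,\ |\gamma|\le p,
\]
a \emph{basic operator}; here $\partial$ refers to all the variables $(t,z)$. Basic operators act componentwise on cochains with entries in the fraction field, and they commute with $\delta$.

Let $M,E,N$ be as in Lemma \ref{model}, and let $k\ge1$. For $0\le i\le7$, let $C_i^j$ be the part of
\[
\bigoplus_{|I|=j+1}g^{-ikp}\,x_I^{-(N+i)p}\,S_K
\]
which has the bidegree of $F_p$. It has a basis given by the standard monomials. Multiplication by $g^{ikp}$ identifies $C_i^\bullet\otimes_K\C$ with $C^\bullet_{N+i}((M\otimes G^{ik})^p\otimes E)$.

\begin{lemma}\label{taylor}
If $k$ is large enough, independently of $M,E,N$, then every basic operator maps $C_i^\bullet$ to $C_{i+1}^\bullet$. It takes cochains with coordinates in $\cR$ of linear size to cochains with the same property, uniformly in the operator.
\end{lemma}

\begin{proof}
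This is Eisenstein's argument. Since $\Lambda$ is \'etale, it has a presentation
\[
\Lambda=\Z[t,z,x_0,y_0][\xi_1,\dots,\xi_l]/(F_1,\dots,F_l)
\]
with invertible Jacobian \cite[Tag 00U9]{St}. Consider the Taylor homomorphism $\mathsf Tu=\sum_\gamma(\partial^{[\gamma]}u)\tau^\gamma$. Apply it to the equations $F_i=0$ and multiply by the inverse of the Jacobian. We find that $\eta=\mathsf T\xi-\xi$ solves an equation $\eta=\Phi(\tau,\eta)$. Here $\Phi$ is polynomial over $\Lambda$, and each of its terms contains some $\tau_i$ or has degree $\ge2$ in $\eta$.

By iteration, a coefficient of order $\nu$ of $\eta$ is an integer polynomial of degree $\le2\nu$ in the coefficients of $\Phi$. Its length is $e^{O(\nu)}$, because the majorant equation has a convergent solution by the implicit function theorem. Hence there is $k'$ with the following property. For each generator $u$ of $S_\cR$ and each $\gamma\neq0$, the element $g^{k'|\gamma|}\partial^{[\gamma]}u$ is an integer polynomial in these generators, of degree $O(|\gamma|)$ and length $e^{O(|\gamma|)}$.

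Since $\mathsf T$ is multiplicative, if $u\in S_\cR$ has linear size and $|\gamma|\le p$, then $g^{k'|\gamma|}\partial^{[\gamma]}u$ lies in $S_\cR$ and has linear size. For $w=g$ or $w=x_I$, and $l=O(p)$, use the binomial expansion
\[
\mathsf T(w^{-l})=w^{-l}\Big(1+\frac{\mathsf Tw-w}{w}\Big)^{-l}.
\]
In order $\le p$ it adds at most $p$ factors $w$ to the denominator, and its binomial coefficients are at most $2^{l+p}$. Finally $g^pz^\mu\in S_\cR$. So any $k\ge k'+2$ will do, by Leibniz' rule and \eqref{red}.
\end{proof}

We fix one such $k$, valid for all of $g_1,\dots,g_\rho$.

\begin{prop}\label{kill}
Let $M$ be admissible, with $M\otimes G^{4k}$ $q$-ample, and let $E$ be a product of powers of $A$ and $B$. For $j>q$, multiplication by $g^{7kp}$ induces the zero map
\[
\HH^j(M^p\otimes E)\longrightarrow\HH^j\big((M\otimes G^{7k})^p\otimes E\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: Siegel's lemma.} Consider the $K$-linear chain maps
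\[
P=\sum_{|\mu|,|\nu|\le p}c_{\mu\nu}\,z^\mu\partial_z^{[\nu]}:\ C_3^\bullet\to C_4^\bullet,\qquad c_{\mu\nu}\in\Q(t).
\]
For large $p$ the complex $C_4^\bullet$ is exact in degree $j$. So for every $P$ there are $K$-linear maps $H:C_3^j\to C_4^{j-1}$ and $H':C_3^{j+1}\to C_4^j$ with
\begin{equation}\label{hom}
P=\delta H+H'\delta\qquad\text{on }C_3^j .
\end{equation}

Regard \eqref{hom} as a linear system in the $c_{\mu\nu}$ and the entries of $H$ and $H'$. Expand in powers of $\vartheta$ and clear the denominators $f^{Cp}$. The system becomes $M_1c=M_2h$, where $M_1,M_2$ are matrices over $\Z[t]$ with $O(p^{2n})$ rows and columns. They have linear size by Lemma \ref{taylor}. Over $\Q(t)$, the image of $M_1$ is contained in that of $M_2$.

Let $u$ be the rank of $M_2$. Keep $u$ independent columns of $M_2$, and set the other components of $h$ equal to zero. Then keep $u$ equations which imply all the others. We obtain $u=O(p^{2n})$ equations in $u+\binom{p+n}{n}^2$ unknowns, and every non-zero solution has $c\ne0$.

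We look for a solution in integer polynomials in $t$ of degree $\le C'p$. If the constant $C'$ is large enough, the number of unknown integers is at least $1+\varepsilon$ times the number of equations between them, with $\varepsilon>0$ independent of $p$. Siegel's lemma \cite[\S2.9]{BG} states that $v$ linear equations in $w>v$ unknowns, with integer coefficients bounded by $Y\geq1$, have a non-zero integer solution bounded by $(wY)^{v/(w-v)}$. Thus \eqref{hom} has a solution in which the $c_{\mu\nu}\in\Z[t]$ are not all zero, and $c_{\mu\nu},H,H'$ have linear size.

\emph{Step 2: commutators.} Choose $(\mu,\nu)$ with $c_{\mu\nu}\ne0$ and $|\mu|+|\nu|$ maximal. Let $\gamma$ be given by Lemma \ref{dio} for $c_{\mu\nu}$. For an operator $Q$ put
\[
\Gamma(Q)=\frac{\ad(\partial_t)^\gamma}{\gamma!}\ \frac{\ad(\partial_z)^\mu}{\mu!}\ \ad(z)^\nu\,Q .
\]
Since $[z_i,\partial_z^{[\nu]}]=-\partial_z^{[\nu-e_i]}$, the maximality of $(\mu,\nu)$ shows that $\Gamma(P)$ is the multiplication by $\pm\partial^{[\gamma]}c_{\mu\nu}$. We also have
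\begin{gather*}
\frac{\ad(\partial)^\mu}{\mu!}Q=\sum_{\kappa\le\mu}(-1)^{|\kappa|}\partial^{[\mu-\kappa]}Q\,\partial^{[\kappa]},\\
\ad(z)^\nu Q=\sum_{\kappa\le\nu}(-1)^{|\kappa|}\binom\nu\kappa z^{\nu-\kappa}Qz^\kappa .
\end{gather*}
So $\Gamma(Q)$ is a sum of at most $e^{Cp}$ terms $\pm Q_1QQ_2$, where $Q_1$ and $Q_2$ are products of three basic operators. In particular $Q_2$ maps $C_0^\bullet$ to $C_3^\bullet$, and $Q_1$ maps $C_4^\bullet$ to $C_7^\bullet$. Hence \eqref{hom} gives
\begin{equation}\label{hom2}
\pm\partial^{[\gamma]}c_{\mu\nu}=\delta\,\Gamma(H)+\Gamma(H')\,\delta\qquad\text{as maps }C_0^j\to C_7^j .
\end{equation}

The maps $\Gamma(H)$ and $\Gamma(H')$ are $K$-linear. To see this, extend $H$ and $H'$ $K$-linearly to all cochains with entries in the fraction field. The commutator of a $K$-linear map with a derivation which preserves $K$ is again $K$-linear.

By Lemma \ref{taylor}, the matrix of $\Gamma(H)$ has linear size, so its entries are $O(e^{Cp})$ as complex numbers. Extend the scalars to $\C$ in \eqref{hom2}, and recall that $|\partial^{[\gamma]}c_{\mu\nu}(t)|\ge e^{-Cp}$. A sequence of cocycles in $C_0^j\otimes\C$ with exponentially bounded coordinates therefore has primitives in $C_7^{j-1}\otimes\C$ with exponentially bounded coordinates. By Lemma \ref{model}, this is the assertion.
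\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{tA}]
We first show, by descending induction on $j>q$, that $\HH^j(M^p\otimes E)=0$ for every admissible $q$-ample $M$ and every product $E$ of powers of $A$ and $B$. This is clear for $j>n$.

We may replace $M$ by a power, treating the residue classes of $p$ separately and changing $E$. By Totaro's openness theorem we may thus assume that $M\otimes G^{-i}$ is admissible and $q$-ample for $0\le i\le7k\rho$. The Koszul complex of $g_1^{7kp},\dots,g_\rho^{7kp}$ resolves $M^p\otimes E$ on the left by sums of the bundles $(M\otimes G^{-7ki})^p\otimes E$, with $1\le i\le\rho$. These have no $\HH^{j'}$ for $j'>j$, by induction. By (b), the map
\[
\HH^j\big((M\otimes G^{-7k})^p\otimes E\big)^{\oplus\rho}\longrightarrow\HH^j(M^p\otimes E)
\]
is onto. It is zero by Proposition \ref{kill}. This completes the induction.

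Any vector bundle $E$ is the quotient of a sum of powers of $A$ by a subbundle. So (b) and another descending induction give
\begin{equation}\label{van}
\HH^j(L^p\otimes E)=0\qquad\text{for all $j>q$ and all $E$.}
\end{equation}

Let $\alpha$ have degree $j>q$. Decompose it orthogonally as $\alpha'+\alpha''$, with $\alpha'\in\ker\db$. Property (a) in degree $j$ gives $\|\alpha'\|\le e^{Cp}\|\db^{\,*}\alpha\|$. The form $\alpha''$ is the minimal primitive of $\db\alpha$, so (a) in degree $j+1$ gives $\|\alpha''\|\le e^{Cp}\|\db\alpha\|$. This proves \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cA}]
The Hodge star identifies $D_p^2$ in degree $j<q$ with the corresponding operator of $L^{-p}\otimes E^*\otimes K_X$ in degree $n-j>n-q$. So \eqref{gap} holds for all $j\ne q$. Every non-zero eigenvalue in degree $q$ also occurs in degree $q-1$ or $q+1$.
\end{proof}

\section{Metrics with corners}\label{s3}

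In this section we prove Theorem \ref{tB}. If the required metric does not exist, we find arbitrarily deep potential wells in which the curvature has many negative eigenvalues. Cocycles of low degree can be pushed out of such wells, and this contradicts \eqref{van}.

Put $s=\lfloor n/(q+1)\rfloor$, and fix a K\"ahler form $\omega$. For a real $(1,1)$-form $\beta$, let $\lambda(\beta)$ be its $s$-th largest eigenvalue with respect to $\omega$. Thus $\lambda(\beta)>0$ means that $\beta$ has at least $s$ positive eigenvalues, and $\lambda(\beta)<0$ that it has at least $n-s+1$ negative ones.

\subsection{Potential wells}
The following use of Perron's method is close to the approximation theorems of S\l odkowski \cite{Slo} and Bungart \cite{Bun}.

\begin{prop}\label{well}
Suppose that a line bundle with curvature form $\theta$ is not $(n-s)$-positive with corners. Then for every $R>0$ there is a continuous function $\psi$ on $X$, with $\min\psi=0$, which has the following property. Near each point $x$ of $\{\psi\le R\}$, it is the minimum of finitely many smooth functions $f_i$ with $\lambda(\theta+dd^cf_i)(x)<1/2$.
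\end{prop}

\begin{proof}
Let $\eta=1/(2R+2)$. Let $\cS_-$ be the set of continuous functions $u$ which near each point $x$ are the maximum of finitely many smooth $f_i$ with
\[
f_i(x)=u(x),\qquad\lambda(\theta+dd^cf_i)(x)>\eta u(x).
\]
Define $\cS_+$ in the same way, with minima and the opposite inequality. Both sets contain constants. If $u\in\cS_-$ and $v\in\cS_+$, then comparing the Hessians at a maximum of $u-v$ shows that $u<v$. So $u_-=\sup\cS_-$ and $u_+=\inf\cS_+$ are bounded. They are respectively lower and upper semicontinuous.

If a smooth function $f$ touches $u_-$ from below at $x$, then $\lambda(\theta+dd^cf)\le\eta f$ at $x$. Suppose not. For small $c>0$, a small ball about $x$, and small $c'>0$, the function $f'=f-c|z|^2+c'$ satisfies $\lambda(\theta+dd^cf')>\eta f'$ on the closed ball. It is smaller than $u_-$ on the boundary and larger than $u_-$ at $x$. As $\cS_-$ is stable under finite maxima, some $u\in\cS_-$ exceeds $f'$ on the boundary. Replacing $u$ by $\max(u,f')$ in the ball gives an element of $\cS_-$ larger than $u_-$ at $x$, which is absurd. Likewise, $\lambda(\theta+dd^cf)\ge\eta f$ at a point where $f$ touches $u_+$ from above.

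We claim that $u_+\le u_-$. Suppose that $u_+-u_-$ has a positive maximum $\mu$, attained at the origin of a chart. The function
\[
u_+(z)-|z|^4-u_-(w)-k|z-w|^2
\]
has maximum points $(z_k,w_k)\to(0,0)$, and $u_+(z_k)-u_-(w_k)\to\mu$ as $k\to\infty$. The theorem on sums \cite[Th.~3.2]{CIL} and the continuity of $\lambda$ give constant real $(1,1)$-forms $P_k\le Q_k$ with
\[
\lambda(\theta+dd^c|z|^4+P_k)(z_k)\ge\eta u_+(z_k),\qquad\lambda(\theta+Q_k)(w_k)\le\eta u_-(w_k).
\]
The first is an inequality between forms on a subspace of dimension $s$, and the second on a subspace of dimension $n-s+1$. Evaluating both on a common unit vector and subtracting gives $\eta\mu\le0$ in the limit. This proves the claim.

If $u_->0$ everywhere, then by compactness some $u\in\cS_-$ is positive, and the bundle is $(n-s)$-positive with corners. So $u_+\le u_-\le0$ at some point, and there is $v\in\cS_+$ with $\min v<1$. Take $\psi=v-\min v$.
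\end{proof}

\subsection{A local vanishing theorem}
Let $g$ be a locally Lipschitz function on an open subset of $\C^n$. Let $\cA^j(g)$ be the space of sequences of $(0,j)$-forms with
\[
\int\big(|\alpha_p|^2+|\db\alpha_p|^2\big)e^{-pg}\le p^C\quad\text{for some }C.
\]
The complex $\cA^\bullet(g)$ increases with $g$. For a smooth $\chi\ge0$ with compact support, put
\[
\cQ(g)=\cA^\bullet(g)/\cA^\bullet(g-\chi).
\]
Using a cut-off function, one sees that $\cQ(g)$ is unchanged if the open set is replaced by any neighbourhood of the support of $\chi$.

\begin{lemma}\label{local}
Let $f_1,\dots,f_l$ be smooth near $0\in\C^n$, and suppose that each $dd^cf_i(0)$ has at least $n-s+1$ negative eigenvalues. There are a ball $U$ about $0$ and $\kappa>0$ with the following property. If $\chi$ is supported in $U$, and if $\chi$ and the $g_i-f_i$ are smooth with $C^2$-norm at most $\kappa$ on $2U$, then
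\[
H^j\big(\cQ(\min\nolimits_ig_i)\big)=0\qquad\text{for }j\le q.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: at most $q+1$ functions.} Let $I$ be a non-empty set of at most $q+1$ indices. The forms $dd^cf_i(0)$, $i\in I$, are negative definite on a common subspace of dimension at least $n-(q+1)(s-1)\ge q+1$. So there are linear coordinates $(z',z'')\in\C^{q+1}\times\C^{n-q-1}$ in which their complex Hessians are at most $-2|dz'|^2+\frac1{2n}|dz''|^2$.

Extend $g_i$ from $U$ to $\C^n$ by cutting off, inside $2U$, its difference with the quadratic Taylor polynomial of $f_i$. If first $U$ and then $\kappa$ are small enough, the complex Hessians of $g_i$ and $g_i-\chi$ are everywhere at most
\[
\beta=-|dz'|^2+\tfrac1n|dz''|^2 .
\]

Put $g=\min_Ig_i$. The smooth weight $\Phi_p=-\log\sum_Ie^{-pg_i}$ differs from $pg$ by at most $\log|I|$, and its complex Hessian is at most $p\beta$. The same holds for $\Phi_p-p\chi$ and $p(g-\chi)$. For $j\le q$, any $n-j$ eigenvalues of such a Hessian have sum at most $-p/n$. The Bochner-Kodaira identity for the flat metric, which is complete, gives for both weights
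\begin{equation}\label{BK}
\|\db\alpha\|^2+\|\db^{\,*}\alpha\|^2\ge\frac pn\|\alpha\|^2\qquad\text{in degrees }j\le q.
\end{equation}

Let $\alpha\in\cA^j(g)$ with $\db\alpha\in\cA^{j+1}(g-\chi)$, where $j\le q$. For each $p$ the two weights define the same $L^2$ space. Let $\alpha'$ be the minimal primitive of $\db\alpha$ for the weight $\Phi_p-p\chi$. By \eqref{BK}, $\alpha'\in\cA^j(g-\chi)$. By \eqref{BK} for the weight $\Phi_p$, the closed form $\alpha-\alpha'$ has a primitive in $\cA^{j-1}(g)$; it is zero if $j=0$. Hence $H^j(\cQ(g))=0$.

\emph{Step 2: any number of functions.} We follow the Mayer-Vietoris argument of Matsumoto \cite{Mat}. For Lipschitz functions $g$ and $g'$, the sequence
\[
0\to\cA^\bullet(\min(g,g'))\to\cA^\bullet(g)\oplus\cA^\bullet(g')\to\cA^\bullet(\max(g,g'))\to0
\]
is exact. Indeed, a form is split by the partition of unity $e^{pg}/(e^{pg}+e^{pg'})$, $e^{pg'}/(e^{pg}+e^{pg'})$, whose logarithmic derivatives are $O(p)$. The same sequence is then exact for $\cQ$.

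For disjoint sets of indices $I\ne\emptyset$ and $J$, put
\[
\cQ_{I,J}=\cQ\big(\max(\min\nolimits_Ig_i,\ \max\nolimits_Jg_i)\big).
\]
For $k\notin I\cup J$ we obtain
\begin{equation}\label{MV}
0\to\cQ_{I\cup\{k\},J}\to\cQ_{I,J}\oplus\cQ_{\{k\},J}\to\cQ_{I,J\cup\{k\}}\to0 .
\end{equation}
We claim that $H^j(\cQ_{I,J})=0$ for $j\le q-|J|$.

If $|I|+|J|\le q+1$, this follows by induction on $|J|$, starting from Step 1 and solving \eqref{MV} for its last term. So the claim holds whenever $|I|=1$, since it is empty for $|J|>q$. The general case follows by induction on $|I|$, solving \eqref{MV} for its first term. The lemma is the case $J=\emptyset$.
\end{proof}

\subsection{Pushing cocycles out of a well}
\begin{proof}[Proof of Theorem \ref{tB}]
Suppose that $L_0$ is $q$-ample and is not $(n-s)$-positive with corners. Let $A$ be very ample. By openness, we may choose $L=L_0^k\otimes A^{-1}$ with $k\geq1$ so large that $L\otimes A^{-j}$ is $q$-ample for $0\le j\le n$. Write $L=B\otimes A^{-m}$ as in \S\ref{s1}, and use the Fubini-Study metrics, so that $\sum|x_i|^2=\sum|y_i|^2=1$. Let $\omega$ and $\theta$ be the curvature forms of $A$ and $L$.

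\emph{Step 1: cocycles of fixed growth.} The $m$-th power of the irrelevant ideal has a finite linear resolution. It gives an exact sequence
\[
\cdots\to\cO(-1)^{\oplus b_1}\to\cO^{\oplus b_0}\to\cO(m)\to0
\]
on $\PP^a$. Pull it back by $[x_0^p:\dots:x_a^p]$ and tensor with $L^p$. We get an exact sequence
\[
\cdots\xrightarrow{\,d\,}\cK_1\xrightarrow{\,d\,}\cK_0\xrightarrow{\,d\,}B^p\to0,\qquad\cK_j=\big((L\otimes A^{-j})^p\big)^{\oplus b_j}.
\]
The maps $d$ are bounded uniformly in $p$. Property (b) applies, since we can pull back a smooth contracting homotopy from $\PP^a$.

Form the total complex of the forms with values in $\cK_0,\dots,\cK_q$, in which a $(0,i)$-form with values in $\cK_j$ has degree $i-j$. A cocycle $c=(c_0,\dots,c_q)$ of degree $0$ has an augmentation $dc_0\in H^0(X,B^p)$, and coboundaries have augmentation zero. By \eqref{van}, $\HH^j(\cK_j)=0$ for $j>q$. Hence each sequence $(y_i^p)_p$ is the augmentation of a cocycle of exponential growth.

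For a Lipschitz function $\Psi$ on $X$, let $\cT(\Psi)$ be this total complex with the growth condition of $\cA^\bullet(\Psi)$. We have found a constant $T$ such that every $(y_i^p)_p$ is the augmentation of a cocycle of $\cT(T)$.

\emph{Step 2: lowering the weight.} Fix $0<\tau<1/2$ with $\tau\theta<\omega/4$. Let $R>0$, and apply Proposition \ref{well} to $L_0^k$, whose curvature form is $\theta+\omega$. At the points of $\{\psi\le R\}$, the branches of $\psi$ satisfy $\lambda(\theta+dd^cf_i)<-1/2$. Put
\[
\Psi_v=T+(1-\tau+v)\psi-vR,\qquad0\le v\le\tau .
\]
For $j\ge0$, consider the form
\[
\theta-j\omega+(1-\tau+v)dd^cf_i=(1-\tau+v)(\theta+dd^cf_i)+(\tau-v)\theta-j\omega .
\]
It has at least $n-s+1$ negative eigenvalues at these points. So Lemma \ref{local} applies near each of them to the local weight of $\cK_j$ plus $\Psi_v$.

Fix $v_0\in[0,\tau]$. Cover $\{\psi\le R\}$ by finitely many balls on which the lemma holds for $\Psi_{v_0}$ and all $j\le q$. Choose smooth functions $\chi_1,\dots,\chi_l\ge0$ supported in these balls, with $\sum\chi_i\ge1$ on $\{\psi\le R\}$. For $v$ near $v_0$ and all small $\varepsilon>0$, put
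\[
\Psi^{(i)}=\Psi_v-\varepsilon R(\chi_1+\dots+\chi_i).
\]
The quotient $\cT(\Psi^{(i-1)})/\cT(\Psi^{(i)})$ has a finite filtration whose graded pieces are sums of complexes $\cQ$ as in Lemma \ref{local}, shifted by $j=0,\dots,q$. So it has no cohomology in degree $0$. Therefore every cocycle of degree $0$ of $\cT(\Psi_v)$ is cohomologous to a cocycle of $\cT(\Psi^{(l)})$. Moreover
\[
\Psi^{(l)}\le\Psi_v+\varepsilon(\psi-R)=\Psi_{v+\varepsilon}.
\]

By compactness of $[0,\tau]$, finitely many such steps lead from $v=0$ to $v=\tau$. Since $\Psi_0\ge T$, each $(y_i^p)_p$ is the augmentation of a cocycle of $\cT(\Psi_\tau)$. In particular
\[
\int_X|y_i|^{2p}e^{-p\Psi_\tau}\le p^C .
\]
Taking $p$-th roots, we get $|y_i|^2\le e^{\Psi_\tau}$ on $X$. At a zero of $\psi$ this gives
\[
1=\sum_i|y_i|^2\le(b+1)\,e^{T-\tau R}.
\]
The constants $T$ and $\tau$ do not depend on $R$, so this is false for large $R$.
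\end{proof}

\begin{proof}[Proof of Corollary \ref{cB}]
Let $\sigma$ be the canonical section of the divisor, and let $u$ be given by Theorem \ref{tB}. The function $u-\log|\sigma|^2$ has the required properties.
\end{proof}

\section{An example}\label{s4}

In this section we prove Proposition \ref{pC}. We first take $n=2q+1$. Put $l=q+1$, $d=2l-1$ and $Z=(\PP^1)^l$. Let $\cO(e_i)$ be the pull-back of $\cO(1)$ from the $i$-th factor. Let $V=\C^{l(d+1)}$ and $\mathcal N=\bigoplus_i\cO(e_i)^{\oplus d}$. Consider the linear maps
\[
\phi:V\to H^0(Z,\mathcal N)=(\C^{2\times d})^l
\]
for which $V\otimes\cO\to\mathcal N$ is onto. The kernel $F_\phi$ has rank $l$, and it inherits a metric from $V$.

Let $X_\phi$ be the bundle of lines in $F_\phi^*$, which has dimension $2q+1$. Let $H$ be its tautological subbundle, with curvature form $\theta_H$. Put
\[
L_\phi=H^N\otimes\cO(-1,\dots,-1),
\]
with curvature form $\theta=N\theta_H-\omega_Z$, where $\omega_Z$ is a K\"ahler form on $Z$.

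\subsection{A general member}
The tuples of $2\times d$ matrices of rank $\le1$, one of which is zero, form a cone of dimension $(l-1)(d+1)$. Its codimension is $l(d+1)=\dim V$. So for general $\phi$ it does not meet $\phi(V\setminus0)$.

For such $\phi$ and $v\ne0$, every zero of the section $\phi(v)$ is non-degenerate. Indeed, at a zero all $l$ matrices have rank at most one, so none of them vanishes. The derivative of $\phi(v)$ at a zero is, up to sign, the second fundamental form of $F_\phi$ applied to $v$. Hence $F_\phi^*$ is Griffiths positive, and $\theta_H$ is non-degenerate with exactly $q$ negative eigenvalues. For large $N$ the same is true of $\theta$.

Fix such a map $\phi'$ with algebraically independent entries, and fix $N$. By \cite{AG}, $L_{\phi'}$ is $q$-ample and its dual is $(n-q)$-ample. These properties are invariant under the automorphisms of $\C$. They therefore hold for every $\phi$ with algebraically independent entries.

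\subsection{A special member}
On $\PP^1$ there is an exact sequence $0\to\cO(-d)\to\cO^{d+1}\to\cO(1)^d\to0$. The direct sum of its pull-backs defines a map $\phi_0$ with $F_{\phi_0}=\bigoplus_i\cO(-de_i)$. Let $v_i$ be a unit vector in the $i$-th summand. On $X_{\phi_0}$ put
\[
w_i([\xi])=-\log\frac{|\xi(v_i)|^2}{|\xi|^2},\qquad\psi=(N-\varepsilon)\min_iw_i .
\]
The function $\psi$ is finite and continuous, because the $v_i$ span $F_{\phi_0}$.

On a fibre of the projection to the $i$-th factor $\PP^1$, the vector $v_i$ can be taken constant. So $\theta_H+dd^cw_i$ vanishes on this fibre wherever $w_i$ is finite. The restriction of $\theta+(N-\varepsilon)dd^cw_i$ to the fibre is then $\varepsilon\theta_H-\omega_Z$, which is negative definite for small $\varepsilon>0$. Thus the curvature of each branch of $\psi$ has at least $2q$ negative eigenvalues at the points where this branch is minimal.

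For $\phi$ near $\phi_0$, define $\psi$ by the same formula, after projecting the $v_i$ orthogonally to $F_\phi$. By compactness, the branches still have $2q$ negative eigenvalues where they are minimal. Choose such a $\phi$ with algebraically independent entries.

Let $u$ be locally the maximum of finitely many smooth functions. At a maximum point of $u-\psi$, an active branch $f$ of $u$ and an active branch $f'$ of $\psi$ satisfy $dd^cf\le dd^cf'$. So $\theta+dd^cf$ has at least $2q$ negative eigenvalues there. Hence $L_\phi$ is not $r$-positive with corners for $r<2q$.

\subsection{Other dimensions}
If $n>2q+1$, take $L_\phi\boxtimes\cO(1)$ on $X_\phi\times\PP^{n-2q-1}$. If $q+2\le n\le2q$, carry out the construction with $q'=n-q-1$ in place of $q$, and take $L_\phi\boxtimes\cO(-1)$ on $X_\phi\times\PP^{q-q'}$.

In both cases the conjugate bundle obtained from $\phi'$ has non-degenerate curvature with $q$ negative eigenvalues. The branches of the pull-back of $\psi$ have at least $2q$ negative eigenvalues in the first case, and $q+q'=n-1$ in the second. The maximum principle above completes the proof of Proposition \ref{pC}. \qed

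\end{document}
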